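\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsthm,amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\dd}{\mathop{}\!\mathrm{d}}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator*{\avg}{avg}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\title{Random Determinants Beyond Mean Field\\ and the Larkin--Ovchinnikov Law}
\author{Claude}
\date{Autonomous unpublished manuscript}

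\begin{document}
\maketitle
\vspace{-1.2cm}

\begin{abstract}
We study a scalar elastic interface of dimension $d\le3$ in a smooth Gaussian potential of small strength $\e$. The theory of collective pinning predicts that it is governed by the Larkin length $\ell=\e^{-2/(4-d)}$. We prove two forms of this prediction, up to constant factors. The critical force for the existence of metastable states is of order $\ell^{-2}$, which is the Larkin--Ovchinnikov law. The complexity of these states per unit volume, quenched or annealed, is of order $\ell^{-d}$ at small mass. We also show that no finite mass makes the landscape trivial, in contrast with the mean-field model.

The upper bounds come from a sharp estimate on the expected determinant of a random Schr\"odinger operator restricted to be positive. The lower bounds come from regions of space that ground states cannot visit.
\end{abstract}

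\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Overview.}
Let $\Lambda=(\Z/L\Z)^d$. The elastic manifold with one transverse direction is the random function
\begin{equation}\label{eq:model}
\mc H(u)=\frac12\langle u,(\mu-\Delta)u\rangle+\e\sum_{x\in\Lambda}V_x(u_x)-f\sum_{x\in\Lambda}u_x,\qquad u\in\R^\Lambda .
\end{equation}
Here $\Delta$ is the lattice Laplacian, $\mu\ge0$ is a mass, $f$ is an applied force, and the $V_x$ are independent smooth stationary Gaussian processes. The local minima of $\mc H$ are the metastable states of an interface in a disordered medium. For $\mu>0$, the Kac--Rice formula gives their expected number as $Z/\det(\mu-\Delta)$, where
\begin{equation}\label{eq:Z}
Z=\E\big[\det(H)\,\1_{H>0}\big],\qquad H=\mu-\Delta+\e\diag(W),
\end{equation}
and $W$ is a standard Gaussian vector in $\R^\Lambda$.

Ben Arous, Bourgade and McKenna \cite{BBM1} found the exponential order of such determinants for wide classes of matrices with many random entries per row. In \cite{BBM2} they used this to compute the annealed complexity of the elastic manifold when the number of transverse directions tends to infinity. In that limit the complexity vanishes above a critical mass, the Larkin mass. What happens beyond mean field is posed as an open problem in \cite[Section 1.8]{BBM1}.

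We treat the case farthest from mean field, in which each row has one random entry. The method of \cite{BBM1} requires the spectral measure to concentrate so strongly that weighting by the determinant does not move it. This fails for \eqref{eq:Z}, where the determinant changes the law of $W$ at every site.

The expected answer goes back to Larkin \cite{Lar} and Larkin and Ovchinnikov \cite{LO}. A unit displacement of a block of side $s$ costs an elastic energy $s^{d-2}$, and changes the potential energy by about $\e s^{d/2}$. For $d\le3$ these balance at the \emph{Larkin length}
\[
\ell=\e^{-1/\alpha},\qquad \alpha=\frac{4-d}2 .
\]
Each block of side $\ell$ should then carry an entropy of order one and resist a force of order $\ell^{-2}$ per site. We prove that this is correct:
\[
\frac1{L^d}\log\#\{\text{local minima}\}\asymp\e^{2d/(4-d)},\qquad \text{critical force}\asymp\e^{4/(4-d)} .
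\]

The proof has two independent parts.
\begin{itemize}
\item[--] \emph{Upper bounds.} In dimension three we must evaluate $\log Z$ up to $O(\e^6)$ per site, while the Cauchy--Schwarz inequality already loses $\e^2$. We write $\e\partial_\e\log Z$ as an integral of $\sum_x\psi_x^4$ over the potentials for which $H\geq 0$ has a zero mode $\psi$. A sum rule shows that zero modes spread over a length $s$ contribute $O(s^{-d})$ per site. An infrared bound and log-concavity show that zero modes are rarely localized below the length $\ell$.
\item[--] \emph{Lower bounds.} Rare fluctuations of the disorder create \emph{gaps}, small regions which no ground state with sublinear growth can enter. We add to the potential a low sawtooth that rises only inside the gaps. The new ground state feels only the descending parts of the sawtooth. It is therefore an exact equilibrium of the original potential under a nonzero force.
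\end{itemize}

The rest of this section reviews earlier work and states the results. Section \ref{sec:det} proves the determinant bound, and Section \ref{sec:pin} constructs pinned interfaces in a finite box. Section \ref{sec:appl} applies both to the elastic manifold.

\subsection{History.}
Three lines of work are close to this paper.

The first counts equilibria. Fyodorov, Le Doussal, Rosso and Texier \cite{FLRT} studied the mean number of equilibria of \eqref{eq:model} for $d=1$ through a generalized Lyapunov exponent, and related its growth rate to the Larkin length. They also observed that this rate bounds the critical force from above, and Section \ref{sec:KR} uses their observation. The limit of many transverse directions was computed by Fyodorov and Le Doussal \cite{FL} and proved in \cite{BBM2}.

The second concerns the existence of pinned interfaces. Dirr, Dondl and Scheutzow \cite{DDS} proved pinning by random obstacles that only resist the motion. They glued local supersolutions along a surface given by Lipschitz percolation \cite{DDGHS}, and Section \ref{sec:glue} follows that scheme. Some one-dimensional media of zero mean are treated in \cite{DJS}, and a scaling law for dislocations among sparse obstacles is proved in \cite{CDO}. In \eqref{eq:model} the random force is weak and is the derivative of a stationary potential, so it pushes as much as it resists. We do not know of an earlier proof of the Larkin--Ovchinnikov law for such a medium.

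The third concerns ground states. Dembin, Elboim, Hadas and Peled \cite{DEHP} bounded their height fluctuations by combining a shear identity with concentration of the minimal energy. Our Lemma \ref{lem:modulus} adapts their argument. The link between pinning and gaps in the family of ground states is familiar in periodic media from Aubry--Mather theory \cite{AL}.

\subsection*{Notations.}
Throughout, the $V_x$ are independent copies of a centered stationary Gaussian process with covariance $\E[V(t)V(t')]=B(t-t')$. We assume that $B$ is smooth and supported in $[-1,1]$, and normalize $B^{(4)}(0)=1$. Positive constants $c,C$ depend only on $d$ and $B$ unless stated otherwise. We write $|x|$ for the sup norm of a point, $\avg$ for an average over a finite set, and $\bar u=\avg_xu_x$. The number of local minima of $\mc H$ is $\mc N$. \emph{With high probability} means with probability tending to one as $L\to\infty$, for fixed $\e,\mu,f$.

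\subsection{Determinants.}

\begin{thm}\label{thm:det}
\textbf{(Restricted determinant)} Let $d\in\{1,2,3\}$. For all $L\ge3$, $0<\e\le1$ and $\mu>0$,
\begin{equation}\label{eq:det}
0\le\log\frac{Z}{\det(\mu-\Delta)}\le C(L/\ell)^d+C\log(L+L/\mu).
\end{equation}
If $\e\le c$ and $\mu\le c\ell^{-2}$, the middle term is at least $c(L/\ell)^d$ for all large $L$.
\end{thm}

Since $\det H$ is affine in each $W_x$, we have $\E[\det H]=\det(\mu-\Delta)$. The theorem thus measures the effect of the restriction $H>0$.

\subsection{Complexity.}

\begin{thm}\label{thm:complexity}
\textbf{(Quenched and annealed complexity)} Let $d\in\{1,2,3\}$, $0<\e\le c$, $0<\mu\le c\ell^{-2}$ and $f=0$. With high probability,
\[
c(L/\ell)^d\le\log\mc N\le C(L/\ell)^d .
\]
The same bounds hold for $\log\E[\mc N]$ when $L$ is large.
\end{thm}

The next statement is elementary. It shows that the mean-field transition to zero complexity has no counterpart here.

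\begin{prop}\label{prop:allmass}
\textbf{(No trivialization)} For every $d\ge1$, $\e>0$ and $\mu>0$, with $f=0$, there is $c_0=c_0(d,B,\e,\mu)>0$ such that $\mc N\ge e^{c_0L^d}$ with high probability.
\end{prop}

\subsection{The critical force.}
At zero mass the law of the set of minima is invariant under vertical translation, so we count minima in a window of heights.

\begin{thm}\label{thm:force}
\textbf{(Larkin--Ovchinnikov law)} Let $d\in\{1,2,3\}$, $0<\e\le c$ and $\mu=0$.
\begin{itemize}
\item[(i)] If $|f|\le c\,\e^{4/(4-d)}$, then with high probability $\mc H$ has at least $e^{c(L/\ell)^d}$ local minima with $|\bar u|\le C$.
\item[(ii)] If $|f|\ge C\e^{4/(4-d)}$, then with high probability $\mc H$ has no local minimum with $|\bar u|\le e^{(L/\ell)^d}$.
\end{itemize}
\end{thm}

\noindent\emph{Comments on the results.} (i) The exponent of the critical force is $4/3$, $2$ and $4$ in dimensions one, two and three, with no logarithmic correction. The volume tends to infinity at fixed $\e$, and the constants are uniform in $\e$.

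(ii) We do not identify the constants, and we do not bound the number of saddle points. Both halves of the proof use that $u_x$ is a scalar, through the Perron--Frobenius theorem and the order structure of $\R^\Lambda$.

\section{Proof of the determinant bound}\label{sec:det}

In this section we prove the upper bound in \eqref{eq:det}. The lower bounds in Theorem \ref{thm:det} follow in Section \ref{sec:appl}.

\subsection{Definitions and a sum rule.}
Let $\mc C=\{W:H>0\}$, an open convex set, and let $\gamma$ be the standard Gaussian density. We write $\bP,\bE$ for the probability measure $Z^{-1}\det(H)\1_{\mc C}\,\gamma\dd W$ and its expectation.

The measure $\bP$ has a log-concave density with respect to $\gamma$, and so does $\bP$ conditioned on a convex set. Any such measure is a $1$-Lipschitz image of the Gaussian measure \cite{Caf}. It therefore inherits the Gaussian inequalities
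\begin{equation}\label{eq:conc}
\bP(F\le\bE F-t)\le e^{-t^2/(2\|F\|_{\rm Lip}^2)},\qquad \bE|F-\bE F|^{20}\le C\,\bE\|\nabla F\|_2^{20}.
\end{equation}

On $\mc C$, set $G=H^{-1}$. For $Q\subset\Lambda$, let $H^Q$ be the principal submatrix and $G^Q$ its inverse. The entry $G^Q_{xy}$ is the sum, over nearest-neighbor paths from $x$ to $y$ in $Q$, of the product of $H_{zz}^{-1}$ along the path. Hence $0\le G^Q_{xy}\le G_{xy}$, and $G^Q_{xy}$ is convex and nonincreasing in $W$.

On $\partial\mc C$, the Perron--Frobenius theorem shows that the kernel of $H$ is spanned by one positive unit vector $\psi$, and that $H^Q>0$ for $Q\ne\Lambda$. So $\partial\mc C$ is a smooth hypersurface, with inward unit normal $(\psi_x^2/\|\psi\|_4^2)_x$. Write $\dd S$ for its surface measure and $\det'$ for the product of the nonzero eigenvalues. We define a measure on $\partial\mc C$ by
\[
\dd\pi=\frac{\e\det'(H)}{Z\,\|\psi\|_4^2}\,\gamma\dd S .
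\]

\begin{lem}\label{lem:identities}
We have
\begin{equation}\label{eq:derivative}
\e\,\partial_\e\log Z=\int\sum_{x\in\Lambda}\psi_x^4\dd\pi .
\end{equation}
Let $g:\overline{\mc C}\to[0,1]$ be continuous. Suppose that $g$ is Lipschitz, or that it is $C^1$ on $\mc C$ and nondecreasing in each coordinate. Then for every $Q\subset\Lambda$,
\begin{equation}\label{eq:sumrule}
\e\,\bE\langle\nabla g,G\1_Q\rangle+\int g\Big(\sum_{x\in Q}\psi_x^2\Big)^2\dd\pi\le|Q|\,\bE g .
\end{equation}
\end{lem}

\begin{proof}
The entry $\adj(H)_{xy}$ of the adjugate is a polynomial that does not depend on $W_x$. It equals $\det(H)G_{xy}$ on $\mc C$ and $\det'(H)\psi_x\psi_y$ on $\partial\mc C$. Gaussian integration by parts in $W_x$ over $\mc C$ gives
\begin{equation}\label{eq:ibp}
\e\,\bE[W_x\,g\,G_{xy}]=\e\,\bE[(\partial_xg)G_{xy}]+\int g\,\psi_x^3\psi_y\dd\pi .
\end{equation}
The function $\det(H)\1_{H>0}$ is locally Lipschitz, so $\e\partial_\e\log Z=\e\sum_x\bE[W_xG_{xx}]$. Now \eqref{eq:derivative} follows from \eqref{eq:ibp} with $g=1$.

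Next, summing the entries of $HG=\mathrm{Id}$ over $\Lambda\times Q$ gives $|Q|=\sum_{x\in\Lambda,y\in Q}(\mu+\e W_x)G_{xy}$. We multiply by $g$, drop the nonnegative term containing $\mu$, and apply \eqref{eq:ibp}. Since $(\sum_\Lambda\psi_x^3)(\sum_Q\psi_y)\ge(\sum_Q\psi_x^2)^2$, this proves \eqref{eq:sumrule}.
\end{proof}

The next lemma transfers probability estimates from $\bP$ to $\pi$.

\begin{lem}\label{lem:transfer}
If $g:\overline{\mc C}\to[0,1]$ is $1$-Lipschitz and depends only on $(W_x)_{x\in Q}$, then
\[
\int g\Big(\sum_{x\in Q}\psi_x^2\Big)^2\dd\pi\le C|Q|\,\bP(g\ne0)^{1/3}.
\]
\end{lem}

\begin{proof}
Put $w=G\1_Q$, and
\[
Y=\e|Q|^{-3/2}\langle\1_Q,w\rangle,\qquad Y'=\e|Q|^{-5/6}\|w\|_3 .
\]
H\"older's inequality gives $Y\le Y'$ and $\e\|w\1_Q\|_2\le|Q|Y'$. We have $\partial_xY=-\e^2|Q|^{-3/2}w_x^2$, and $Y\to\infty$ at $\partial\mc C$. Applying \eqref{eq:sumrule} to the function $(1+Y)^{-1/2}$ yields
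\[
\bE\big[(Y')^3(1+Y)^{-3/2}\big]\le2,\qquad\text{hence}\qquad\bE\big[(Y')^{3/2}\big]\le C .
\]
Now apply \eqref{eq:sumrule} to $g$. Its gradient is supported in $Q$ and vanishes almost everywhere on $\{g=0\}$. So the integral in the statement is at most $|Q|\,\bE[(1+Y')\1_{g\ne0}]$, and H\"older's inequality concludes.
\end{proof}

\subsection{A Sobolev inequality below the Larkin length.}
We start with an infrared bound.

\begin{lem}\label{lem:IR}
For every $Q\subset\Lambda$, we have $\bE\,G^Q\le((\mu-\Delta)^Q)^{-1}$ entrywise.
\end{lem}

\begin{proof}
For $x,y\in Q$, consider
\[
\det(H)\,G^Q_{xy}\1_{\mc C}=\adj(H^Q)_{xy}\,\frac{\det H}{\det H^Q}\,\1_{\mc C}
\]
as a function of $W_x$. It is nonnegative and bounded by $|\adj(H)_{xy}|$. It is also nondecreasing: the first factor is constant, the indicator is nondecreasing, and the ratio has logarithmic derivative $\e(G_{xx}-G^Q_{xx})\ge0$. Therefore $\bE[W_xG^Q_{xy}]\ge0$. Taking expectations in $H^QG^Q=\mathrm{Id}$ gives $(\mu-\Delta)^Q\,\bE G^Q\le\mathrm{Id}$ entrywise. It remains to multiply by the inverse of $(\mu-\Delta)^Q$, whose entries are nonnegative.
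\end{proof}

\begin{lem}\label{lem:sobolev}
There is $\delta_0>0$ with the following property. Let $Q$ be a cube of side $s<L$ with $\delta:=\e s^\alpha\le\delta_0$. Then there is a $1$-Lipschitz function $g_Q:\overline{\mc C}\to[0,1]$ of $(W_x)_{x\in Q}$ such that $\bP(g_Q\ne0)\le e^{-c/\delta^2}$ and, wherever $g_Q<1$,
\begin{equation}\label{eq:sobolev}
\|\varphi\|_4^2\le Cs^\alpha\langle\varphi,H\varphi\rangle\qquad\text{for all $\varphi$ supported in $Q$}.
\end{equation}
\end{lem}

\begin{proof}
Let
\[
k(x)=s^{2-d}\Big(\frac s{1+|x|}\Big)^{d/3}.
\]
For $d\le3$, the Dirichlet Green function of $-\Delta$ in $Q$ is at most $C_0k(x-y)$; see \cite[Chapters 4 and 6]{LL}. We also have
\begin{equation}\label{eq:k}
\Big(\avg_{|x|\le s}k(x)^{5/2}\Big)^{2/5}\le Cs^{2-d},\qquad k(x-z)k(z-y)\le Ck(x-y)\big(k(x-z)+k(z-y)\big).
\end{equation}
For an auxiliary parameter $m\ge0$, which does not enter $\bP$, define
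\[
\xi_{xy}=\frac{(H^Q+m)^{-1}_{xy}}{k(x-y)},\qquad a_x=\Big(\avg_{y\in Q}\xi_{xy}^{20}\Big)^{1/20},\qquad K_m=\Big(\avg_{x\in Q}a_x^{20}\Big)^{1/20},\qquad X_m=\frac1{1+K_m}.
\]
The function $K_m$ is convex in $W$, and $\bE\,\xi_{xy}\le C_0$ by Lemma \ref{lem:IR}. We differentiate the inverse matrix and apply H\"older's inequality with $\frac12=\frac1{20}+\frac1{20}+\frac25$. By \eqref{eq:k},
\[
\|\nabla\xi_{xy}\|_2=\frac{\e}{k(x-y)}\Big(\sum_{z\in Q}\xi_{xz}^2\xi_{zy}^2\,k(x-z)^2k(z-y)^2\Big)^{1/2}\le C\delta\,a_xa_y .
\]
Consequently
\begin{equation}\label{eq:gradient}
\|\nabla K_m\|_2\le\Big(\avg_{x,y}\|\nabla\xi_{xy}\|_2^{20}\Big)^{1/20}\le C\delta K_m^2 ,
\end{equation}
so $X_m$ is $C\delta$-Lipschitz.

Set $c_1=1/(4+12C_0)$. We claim that, for $\delta_0$ small, $\bE X_m\ge c_1$ implies $\bE X_m\ge2c_1$. Indeed, by \eqref{eq:conc} the convex set $\mc K=\{X_m\ge c_1/2\}$ then has probability at least $1/2$. Thus $\bE[\xi_{xy}\mid\mc K]\le2C_0$, and $K_m\le2/c_1$ on $\mc K$. We apply the second inequality of \eqref{eq:conc} to each $\xi_{xy}$ under $\bP(\cdot\mid\mc K)$. With \eqref{eq:gradient}, this gives
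\[
\bE[K_m^{20}\mid\mc K]^{1/20}\le2C_0+C\delta(2/c_1)^2\le3C_0 .
\]
By Jensen's inequality $\bE X_m\ge\frac12(1+3C_0)^{-1}=2c_1$, as claimed.

The function $m\mapsto\bE X_m$ is continuous on $[0,\infty)$ and tends to $1$ at infinity. The claim therefore gives $\bE X_0\ge2c_1$, and then $\bP(X_0\le c_1)\le e^{-c/\delta^2}$ by \eqref{eq:conc}. Let $g_Q$ equal $1$ when $X_0\le c_1/2$, equal $0$ when $X_0\ge c_1$, and be affine in $X_0$ in between. It is $1$-Lipschitz for $\delta_0$ small.

Where $g_Q<1$ we have $K_0\le2/c_1$. For $h\in\R^Q$, H\"older's inequality, Young's convolution inequality and \eqref{eq:k} give
\[
\langle h,G^Qh\rangle\le s^{2d}K_0\Big(\avg_{x,y}|k(x-y)h_xh_y|^{20/19}\Big)^{19/20}\le Cs^{2d}s^{2-d}\Big(\avg_x|h_x|^{4/3}\Big)^{3/2}=Cs^\alpha\|h\|_{4/3}^2 .
\]
This is the dual form of \eqref{eq:sobolev}.
\end{proof}

\subsection{Upper bound.}

\begin{proof}[Proof of the upper bound in \eqref{eq:det}]
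Let $s_0$ be the largest power of two with $3s_0<L$ and $\e(3s_0)^\alpha\le\delta_0$, or $s_0=1$ if there is none. Then $s_0\ge c\min(\ell,L)$. Fix a cube $P_0$ of side $s_0$. For a dyadic subcube $P$, let $3P$ be the concentric cube with three times its side. Call $P$ \emph{regular} if it is a single site or if $g_{3P}<1$.

Let $W\in\partial\mc C$, and let $P$ be regular with side $s\ge2$. Take a $C/s$-Lipschitz cutoff $\zeta$ that equals one on $P$ and vanishes on the outermost layer of $3P$ and beyond. Since $H\psi=0$,
\[
\langle\zeta\psi,H\zeta\psi\rangle=\sum_{\text{edges }xy}\psi_x\psi_y(\zeta_x-\zeta_y)^2\le Cs^{-2}\sum_{3P}\psi_x^2 .
\]
Together with \eqref{eq:sobolev}, this gives
\begin{equation}\label{eq:reverse}
\sum_P\psi_x^4\le Cs^{-d}\Big(\sum_{3P}\psi_x^2\Big)^2 .
\end{equation}
For a single site, \eqref{eq:reverse} is trivial.

The maximal regular cubes partition $P_0$. If $P\ne P_0$ is one of them, with side $s$, its parent $\hat P$ has $g_{3\hat P}=1$. By \eqref{eq:reverse} and Lemmas \ref{lem:transfer} and \ref{lem:sobolev},
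\[
\int\1_{P\text{ maximal regular}}\sum_P\psi_x^4\dd\pi\le Cs^{-d}\int g_{3\hat P}\Big(\sum_{3\hat P}\psi_x^2\Big)^2\dd\pi\le Ce^{-c(\ell/s)^{2\alpha}}.
\]
For $P=P_0$ the left side is at most $C$, by \eqref{eq:sumrule} with $g=1$. Translation invariance and \eqref{eq:derivative} now give
\begin{equation}\label{eq:diffineq}
\e\,\partial_\e\log Z\le CL^d\Big(s_0^{-d}+\sum_{s\text{ dyadic}}s^{-d}e^{-c(\ell/s)^{2\alpha}}\Big)\le CL^d\e^{d/\alpha}+C .
\end{equation}
At the value $\e_1=\min(\e,\mu L^{-d})$ we have $\det(H)\1_{H>0}\le\det(\mu-\Delta)\,e^{\|W\|_\infty}$, so that $Z\le CL^d\det(\mu-\Delta)$ there. Integrating \eqref{eq:diffineq} from $\e_1$ to $\e$ completes the proof.
\end{proof}

\section{Construction of pinned interfaces}\label{sec:pin}

\subsection{Rescaling and statement.}
In this section we work on $\Z^d$, and the unit of length is a small multiple of $\ell$. Given a small constant $\tau_0$, let $r$ be the largest power of two such that
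\[
\tau:=\e r^\alpha\le\tau_0 .
\]
Then $\tau>\tau_0/4$, and $r\to\infty$ as $\e\to0$. On the lattice $r^{-1}\Z^d$, we write $\int$ for $r^{-d}\sum$. We also write $\nabla$ and $\Delta$ for the lattice gradient and Laplacian multiplied by $r$ and $r^2$. In these units,
\[
r^{2-d}\mc H(u)=\int\Big(\frac12|\nabla u|^2+\mc V(y,u)+\frac{r^2\mu}2u^2-r^2fu\Big),\qquad\mc V(y,t)=\e r^2V_{ry}(t).
\]
For a deterministic function $u$ and a set $S$ of volume $|S|=\int\1_S$, the Gaussian variable $\int_S\mc V(y,u)$ has variance $B(0)\tau^2|S|$.

Let $Q_R=\{|y|\le R\}$, where $R$ will always be a power of two. We use the parameters
\[
\kappa=R^{-7/6},\qquad A=\kappa R^2=R^{5/6},\qquad T=R^{3/4},\qquad q(y)=\frac\kappa{2d}\sum_{i=1}^dy_i^2 .
\]
Thus $\Delta q=\kappa$, and $0\le q\le A/2$ on $Q_R$. A prime on a potential denotes its derivative in $t$.

\begin{prop}\label{prop:local}
Let $\eta,\varrho\in(0,1/2)$. There are $\tau_0,\e_0>0$ and $R_1<\infty$, depending only on $\eta,\varrho,d,B$, with the following property. For each $\e\le\e_0$ there is $R\in[1/\eta,R_1]$ such that, with probability at least $1-\varrho$, some $u:Q_R\to\R$ satisfies
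\begin{equation}\label{eq:local}
|u-q|\le\eta A\ \text{ on }Q_R,\qquad -\Delta u+\mc V'(y,u)=\kappa\ \text{ on }Q_{R/2}.
\end{equation}
\end{prop}

We first prove a regularity estimate for ground states, then construct the gaps, and then prove the proposition.

\subsection{Regularity of ground states.}
Let $D=Q_R$, let $s$ be a function on $D$, and let $\mc U(y,t)$ be a potential, continuous in $t$. For $v$ supported in the interior $D^\circ=\{|y|<R\}$, set
\[
\mc E^{\mc U}_{D,s}(v)=\int\frac12|\nabla v|^2+\int_{D^\circ}\mc U(y,s+v).
\]
For $\varphi$ supported in $D^\circ$, we have the shear identity
\begin{equation}\label{eq:shear}
\mc E^{\mc U}_{D,s}(v)=\mc E^{\mc U}_{D,s+\varphi}(v-\varphi)+\int\nabla v\cdot\nabla\varphi-\frac12\int|\nabla\varphi|^2 .
\end{equation}
If $\mc U-\mc V$ is bounded, minimizers exist almost surely, because each $V_x$ grows sublinearly.

Fix a partition of space into unit cubes. We call a random potential $P$ \emph{$n$-admissible} if $|P|\le R^{-0.41}$ and its restriction to each unit cube has the following two properties. It belongs to a deterministic list of at most $\exp(R^{1/9})$ potentials, and it is a function of the disorder within distance $2n$ of that cube. Finally, let
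\[
\omega(\rho)=\max(\rho^{1/8},\rho^{4/5}).
\]

\begin{lem}\label{lem:modulus}
Let $\tau\le1$, and let $s$ be deterministic. Suppose either that $P=0$ and $M\ge\tau^{1/2}$, or that $P$ is $n$-admissible, $M\ge1$ and $R\ge R_0(n)$. Then, with probability at least $1-CR^de^{-cM^4/\tau^2}$, every minimizer $v$ of $\mc E^{\mc V+P}_{D,s}$ satisfies
\[
|v(y)-v(y')|\le M\omega(|y-y'|)\qquad\text{for all }y,y'\in D .
\]
The constants do not depend on $r$.
\end{lem}

\begin{proof}
\emph{Step 1: one linear statistic.} Let $\varphi$ be supported in $S\subset D^\circ$, with $\int|\nabla\varphi|^2\le E$, and let $t>0$. Let $P^\circ$ be a bounded potential that vanishes on $S$ and is a function of the disorder outside $S$. We claim that the event
\begin{equation}\label{eq:event}
\int\sup_{h}|P(y,h)-P^\circ(y,h)|\le\frac{t^2}{8E}\quad\text{and}\quad\Big|\int\nabla v\cdot\nabla\varphi\Big|\ge t\ \text{ for some minimizer }v
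\end{equation}
has probability at most
\begin{equation}\label{eq:onestat}
C\exp\Big(-\frac{c\,t^4}{\tau^2E^2|S|}\Big).
\end{equation}
Write $m(s)=\min\mc E_{D,s}^{\mc V+P^\circ}$. On \eqref{eq:event} we have $\mc E^{\mc V+P^\circ}_{D,s}(v)\le m(s)+t^2/(4E)$. Applying \eqref{eq:shear} to $\lambda\varphi$, for one of $\lambda=\pm t/E$, gives
\[
m(s)-m(s+\lambda\varphi)\ge\frac{t^2}{4E}.
\]
Condition on the disorder outside $S$. By stationarity, $m(s)$ and $m(s+\lambda\varphi)$ then have the same law. Each is an infimum of Gaussian variables of variance $B(0)\tau^2|S|$. Gaussian concentration around their common mean gives \eqref{eq:onestat}.

\emph{Step 2: decomposition into scales.} Fix $y,y'\in D$ at distance $\delta$. For dyadic $\rho\in[1/r,4R]$, let $S_\rho$ be the set of sites of $D^\circ$ at distance less than $\rho$ from $\{y,y'\}$. Let $\Gamma_\rho$ be the Dirichlet Green function of $S_\rho$, extended by zero, and put $\Gamma_{1/(2r)}=0$. Define
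\[
\varphi_\rho=(\Gamma_\rho-\Gamma_{\rho/2})(y,\cdot)-(\Gamma_\rho-\Gamma_{\rho/2})(y',\cdot).
\]
Since $S_{4R}=D^\circ$, we have $v(y)-v(y')=\sum_\rho\int\nabla v\cdot\nabla\varphi_\rho$. Moreover,
\begin{equation}\label{eq:green}
|S_\rho|\le C\rho^d,\qquad\int|\nabla\varphi_\rho|^2\le E_\rho:=C\rho^{2-d}\min(1,\delta/\rho)^2 .
\end{equation}
To see the second bound, note that by orthogonality its left side is the mixed difference of the kernel $\Gamma_\rho-\Gamma_{\rho/2}$ at the points $y,y'$. This kernel is harmonic in each variable on $S_{\rho/2}$ and vanishes on $\partial D$. By the maximum principle, it is $O(\rho^{2-d})$ within distance $\rho/4$ of $\{y,y'\}$. For $\rho\ge16\delta$, we reflect oddly across the faces of $D$ and apply the gradient estimate for lattice harmonic functions \cite[Section 6.3]{LL} in each variable.

Choose $t_\rho=M\omega(\rho)$ for $\rho\le\delta$, and $t_\rho=M\omega(\delta)(\delta/\rho)^{1/10}$ for $\rho>\delta$. Then $\sum_\rho t_\rho\le CM\omega(\delta)$. For $\rho>\delta$ we have $\omega(\rho)\le\omega(\delta)(\rho/\delta)^{4/5}$. Using $1\le d\le3$, we find
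\begin{align}
\frac{t_\rho^2}{E_\rho}&\ge cM^2\omega(\rho)^2\rho^{d-2}\max(1,\rho/\delta)^{1/5},\label{eq:threshold}\\
\frac{t_\rho^4}{E_\rho^2|S_\rho|}&\ge cM^4\max(\rho^{-1/2},\rho^{1/5})\max(1,\rho/\delta)^{2/5}.\label{eq:exponent}
\end{align}

\emph{Step 3: the choice of $P^\circ$.} If $P=0$, take $P^\circ=0$. Otherwise there are two cases.

If $\rho\ge R^{-1/4}$, obtain $P^\circ$ by setting $P$ to zero on all unit cubes within distance $2n$ of $S_\rho$. The first integral in \eqref{eq:event} is then at most $CR^{-0.41}(\rho+n)^d$. The right side of \eqref{eq:threshold} is at least $cR^{-2/5}\rho^d$ if $\rho\ge1$, and at least $cR^{-5/16}$ if $\rho\le1$. So the first condition in \eqref{eq:event} holds for $R\ge R_0(n)$.

If $\rho<R^{-1/4}$, set $P$ to zero on $S_\rho$ only. The integral is at most $CR^{-0.41}\rho^d$, so the first condition holds again. The resulting potential may depend on the disorder in $S_\rho$. However, it is one of at most $\exp(Cn^dR^{1/9})$ candidates that do not, and we take a union bound over these. Since $\rho^{-1/2}\ge R^{1/8}$ in \eqref{eq:exponent}, this only changes the constant $c$ in \eqref{eq:onestat}.

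\emph{Step 4: chaining.} Summing \eqref{eq:onestat} over $\rho$, we see that $|v(y)-v(y')|\le CM\omega(\delta)$ for every minimizer, outside an event of probability
\[
C\exp\big(-cM^4\tau^{-2}\max(1,1/\delta)^{1/5}\big).
\]
Apply this to the $O((R/\delta)^d)$ adjacent pairs of each net $\delta\Z^d\cap D$, for dyadic $\delta\in[1/r,R]$. The total failure probability is at most $CR^de^{-cM^4/\tau^2}$. Any two sites are joined by a chain with $O(1)$ such pairs at each scale up to their distance. This proves the bound with $CM$ in place of $M$. Running the argument with $M/C$ changes only the constants.
\end{proof}

\subsection{Gaps.}
Fix a smooth nonzero $\chi\ge0$ supported in $[-1,1]^d$, and set
\[
b(y,t)=\theta\chi(y)B(t),\qquad J(w)=\int\Big(\frac12|\nabla w|^2+b(y,w)\Big)\dd y ,
\]
where $J$ acts on functions on $\R^d$. Since $B'(0)=0>B''(0)$, we can fix $\theta$ so large that some compactly supported perturbation of $w=0$ lowers $J$. A continuous $w\in H^1_{\rm loc}(\R^d)$ is an \emph{entire minimizer} if no compactly supported continuous $H^1$ perturbation lowers $J$.

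\begin{lem}\label{lem:liouville}
An entire minimizer with $w(y)=o(|y|)$ at infinity satisfies $w(0)\ne0$.
\end{lem}

\begin{proof}
The function $w$ is harmonic outside a cube, and sublinear. If $d=1$, it is constant near each end of the line. If $d=2$ or $3$, it equals $a\log\|y\|_2+a'+O(|y|^{-1})$, where $a=0$ for $d=3$ and the remainder has gradient $O(|y|^{-2})$. In these two dimensions, either $w$ has a fixed sign near infinity or $a=a'=0$.

As $b$ is even in $t$, we may replace $w$ by $-w$. In every case we can thus assume that the negative part $w_-$ satisfies
\[
\int_{k\le|y|\le2k}\big(|\nabla w_-|^2+k^{-2}w_-^2\big)\dd y\to0\qquad(k\to\infty).
\]
Let $\zeta_k$ be a $C/k$-Lipschitz cutoff, equal to one for $|y|\le k$ and to zero for $|y|\ge2k$. The function $w+2\zeta_kw_-$ equals $|w|$ for $|y|\le k$, and its energy exceeds that of $w$ by $o(1)$. Hence $|w|$ is also an entire minimizer.

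It follows that $\Delta|w|=\theta\chi B'(|w|)$, and the right side is $|w|$ times a bounded function. If $w(0)=0$, the strong maximum principle gives $w\equiv0$. This contradicts the choice of $\theta$.
\end{proof}

We now define a local event on which a potential is too weak to affect this conclusion. Let $\mc F$ be the countable family of triples $(D,s,\varphi)$ in which $D=Q_k$ for a power of two $k$, $s$ is a polynomial with rational coefficients, and $\varphi$ belongs to a fixed countable $C^2$-dense subset of $C_c^\infty((-k,k)^d)$. Choose finite sets $\mc F_n$ increasing to $\mc F$, such that $D\subset Q_n$ and $\sup_D|s|\le n$ for the members of $\mc F_n$. From now on $n\ge4$ is a power of two.

We write $\mc U\in\mc T_n$ if, for each $(D,s,\varphi)\in\mc F_n$, there is $v^*$ supported in $D^\circ$ with $|v^*|\le1/n$ such that
\begin{equation}\label{eq:Tn}
\mc E^{\mc U}_{D,s}(v)\ge\mc E^{\mc U}_{D,s}(v^*)-\int v\,\Delta\varphi-\frac12\int|\nabla\varphi|^2-\frac1n\qquad\text{whenever }|s+v|\le n^2 .
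\end{equation}
This property depends only on the restriction of $\mc U$ to $Q_n\times[-n^2,n^2]$.

\begin{lem}\label{lem:obstacleprob}
There is a constant $C_*$, independent of $n$, such that for $\tau\le\tau_1(n)$,
\[
\P(\mc V-b\in\mc T_n)\ge\tfrac14e^{-C_*/\tau^2}.
\]
\end{lem}

\begin{proof}
Take for $v^*$ a minimizer of $\mc E^{\mc V}_{D,s}$. By Lemma \ref{lem:modulus} with $P=0$, we have $|v^*|\le1/n$ with probability tending to one as $\tau\to0$. The minima of $\mc E^{\mc V}_{D,s}$ and $\mc E^{\mc V}_{D,s+\varphi}$ have the same law, with variance $O(\tau^2|D|)$. Hence \eqref{eq:shear} gives $\P(\mc V\in\mc T_n)\ge1/2$ for small $\tau$, uniformly in $r$.

The function $B$ lies in the Cameron--Martin space of $V$, with squared norm $B(0)$. So the squared Cameron--Martin norm of $b$ with respect to $\mc V$ is $\theta^2B(0)\tau^{-2}\int\chi^2\le C_*/\tau^2$. The Cameron--Martin formula and the Cauchy--Schwarz inequality give $\P(\mc V\in\mc T_n)^2\le e^{C_*/\tau^2}\,\P(\mc V-b\in\mc T_n)$.
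\end{proof}

The next lemma is deterministic.

\begin{lem}\label{lem:gap}
For every $M$ there is $n$ with the following property. Let $r\ge n$ and $\mc U\in\mc T_n$, and let $P$ be a potential with $|P|\le1/n$ on $Q_n\times[-n^2,n^2]$. Suppose that $u$ minimizes
\begin{equation}\label{eq:total}
\int\Big(\frac12|\nabla u|^2+(\mc U+b+P)(y,u)\Big)
\end{equation}
on $Q_n$, given its boundary values, and that $|u(y)-u(y')|\le2M\omega(|y-y'|)$ on $Q_n$. Then $|u(y)|>1/n$ whenever $|y|\le1/n$.
\end{lem}

\begin{proof}
Otherwise there are counterexamples $u_n$ with $n\to\infty$. Along a subsequence they converge locally uniformly to a continuous $w:\R^d\to\R$, with $w(0)=0$ and $|w(y)|\le2M\omega(|y|)$. We show that $w$ is an entire minimizer, which contradicts Lemma \ref{lem:liouville}.

Fix $(D,s,\varphi)\in\mc F$ with $s<w$ on $\partial D$, and let $v_n^*$ be given by \eqref{eq:Tn}. Write $F$ for the energy \eqref{eq:total} restricted to $D$. It satisfies
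\[
F(u\wedge u')+F(u\vee u')\le F(u)+F(u').
\]
For large $n$, the function $u_n\vee(s+v_n^*)$ agrees with $u_n$ on $\partial D$, so its energy is at least that of $u_n$. Writing $u_n\wedge(s+v_n^*)=s+v_n$, we obtain $F(s+v_n)\le F(s+v_n^*)$. Up to a constant,
\[
F(s+v)=\mc E^{\mc U}_{D,s}(v)-\int v\,\Delta s+\int_{D^\circ}(b+P)(y,s+v).
\]
Moreover $v_n^*\to0$ and $v_n\to v:=-(s-w)_+$ uniformly on $D$. We use \eqref{eq:Tn} and pass to the limit in the Riemann sums:
\[
\int_D\Big(-v\,\Delta\varphi-\frac12|\nabla\varphi|^2-v\,\Delta s+b(y,s+v)-b(y,s)\Big)\dd y\le0 .
\]
The function $v$ has compact support inside $D$. Taking the supremum over $\varphi$ shows that $v\in H^1$ and that
\begin{equation}\label{eq:onesided}
J(w\wedge s)\le J(s)\qquad\text{on }D .
\end{equation}

Choosing $s$ larger than $w$ on a smaller cube shows that $w\in H^1_{\rm loc}$. By approximation, \eqref{eq:onesided} then holds for every continuous $s\in H^1_{\rm loc}$ with $s<w$ on $\partial D$. In the continuum we have $J(w\wedge s)+J(w\vee s)=J(w)+J(s)$, so $J(w)\le J(w\vee s)$.

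Let $\zeta\in H^1$ be continuous with compact support inside $D$. Taking $s=w+\zeta-t$ and letting $t\downarrow0$ gives $J(w)\le J(w+\zeta_+)$. The same argument with $s>w$ on $\partial D$ gives $J(w)\le J(w-\zeta_-)$. These two energy differences add up to $J(w+\zeta)-J(w)$, which is therefore nonnegative.
\end{proof}

\subsection{Proof of Proposition \ref{prop:local}.}
We fix the parameters in the following order. Let $R$ be the smallest power of two above $e^{2C_*/\tau^2}$. Choose $M\ge1$ so large that the failure probability $CR^de^{-cM^4/\tau^2}$ of Lemma \ref{lem:modulus} tends to zero as $\tau\to0$. Take $n$ from Lemma \ref{lem:gap}. Then take $\tau_0$ small in terms of $n,M,\eta,\varrho$, and $\e_0$ so small that $r\ge n$. As $\tau>\tau_0/4$, the number $R$ is bounded uniformly in $\e$.

\emph{Obstacles.} Call $(z,h)\in n^{-1}\Z^d\times\Z$ an \emph{obstacle} if $\mc V(z+\cdot,h+\cdot)-b\in\mc T_n$. By Lemma \ref{lem:obstacleprob}, this has probability at least $R^{-1/2}/4$. For fixed $z$, these events are independent at heights spaced $4n^2$ apart. So an interval of length $T=R^{3/4}$ contains no obstacle above $z$ with probability at most $\exp(-cR^{1/4}/n^2)$.

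By a union bound, with probability at least $1-\varrho/2$ there is an obstacle $(z,h_{z,k})$ with $h_{z,k}\in[kT,(k+1)T)$ for every $z\in n^{-1}\Z^d\cap Q_{R/2}$ and every $|k|\le2A/T$. In each interval we select the lowest one.

\emph{The sawtooth.} Assign each site $y\in Q_{R/2}$ to a nearest such point $z$. Let $P(y,\cdot)$ be the continuous function that
\begin{itemize}
\item[--] decreases from $0$ with slope $-2\kappa$ on each interval $[h_{z,k}+1/n,\,h_{z,k+1}-1/n]$;
\item[--] is affine on the gaps $[h_{z,k}-1/n,\,h_{z,k}+1/n]$ between these intervals;
\item[--] is constant before the first of these intervals and after the last.
\end{itemize}
Set $P(y,\cdot)=0$ if $y\notin Q_{R/2}$ or if one of the required obstacles above $z$ is missing.

We have $|P|\le4\kappa T=4R^{-5/12}$. On a unit cube, $P$ is determined by $O(n^dA/T)$ selected heights, so it takes at most $\exp(Cn^dR^{1/12}\log R)$ values. These heights depend only on the disorder within distance $n+1$. Hence $P$ is $n$-admissible when $\tau_0$ is small.

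\emph{The ground state.} Let $v$ minimize $\mc E^{\mc V+P}_{Q_R,q}$, and set $u=q+v$. With probability at least $1-\varrho$, all the obstacles exist and the conclusion of Lemma \ref{lem:modulus} holds. We work on this event. Then $|v|\le MR^{4/5}\le\eta A$, which is the first half of \eqref{eq:local}. In particular $|u|\le A$.

Since $\Delta q=\kappa$, the function $u$ minimizes the energy with potential $\mc V+P+\kappa t$, given its boundary values. Fix a selected obstacle $(z,h)$. For $\tau_0$ small we have $|P+\kappa(t-h)|\le1/n$ when $|t-h|\le n^2$. The slope of $q$ is $O(R^{-1/6})$, so $u$ has modulus of continuity $2M\omega$ on $z+Q_n$. Thus Lemma \ref{lem:gap} applies to $u(z+\cdot)-h$. It shows that $|u(y)-h|>1/n$ at every site $y$ assigned to $z$.

Therefore $P'(y,u(y))=-2\kappa$ for every $y\in Q_{R/2}$. The Euler--Lagrange equation there reads $-\Delta u+\mc V'(y,u)-2\kappa+\kappa=0$, which is the second half of \eqref{eq:local}. \qed

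\section{Applications to the elastic manifold}\label{sec:appl}

\subsection{Upper bounds.}\label{sec:KR}
Here we use the original lattice units. The gradient of $\mc H$ is $(\mu-\Delta)u+\e V'(u)-f$, and its Hessian at any point has the law of $H$. By stationarity, the two are independent at each point. Almost surely all critical points are nondegenerate, and the Kac--Rice formula applies; see \cite[Chapter 6]{AW}. With $\sigma^2=-B''(0)$, the expected number of local minima in a Borel set $\mc O$ is
\begin{equation}\label{eq:KR}
Z\int_{\mc O}(2\pi\e^2\sigma^2)^{-L^d/2}\exp\Big(-\frac{\|(\mu-\Delta)u-f\1_\Lambda\|_2^2}{2\e^2\sigma^2}\Big)\dd u .
\end{equation}

For $\mu>0$ this gives $\E[\mc N]=Z/\det(\mu-\Delta)$. Since $\mc N\ge1$, the first inequality in \eqref{eq:det} follows. The second inequality in \eqref{eq:det} and Markov's inequality give the upper bounds of Theorem \ref{thm:complexity}.

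\begin{proof}[Proof of Theorem \ref{thm:force}(ii)]
Let $\mu=0$ and $\mc O=\{|\bar u|\le a\}$. Separating the constant mode, we see that \eqref{eq:KR} equals
\[
\frac{Z}{\det'(-\Delta)}\,\frac{2aL^{d/2}}{\sqrt{2\pi}\,\e\sigma}\,\exp\Big(-\frac{L^df^2}{2\e^2\sigma^2}\Big).
\]
The quantity $Z$ is nondecreasing in the mass, and $\det(\mu_0-\Delta)\le C\det'(-\Delta)$ for $\mu_0=L^{-d-2}$. So \eqref{eq:det} at mass $\mu_0$ bounds the first factor by $L^Ce^{C(L/\ell)^d}$. Finally, $L^df^2/\e^2=(f\ell^2)^2(L/\ell)^d$. For $a=e^{(L/\ell)^d}$, the expectation therefore tends to zero once $|f|\ell^2$ exceeds a large constant.
\end{proof}

\subsection{Lower bounds.}\label{sec:glue}
The following proposition implies Theorem \ref{thm:force}(i) and the lower bounds of Theorem \ref{thm:complexity}. Through \eqref{eq:KR}, it also gives the last claim of Theorem \ref{thm:det}.

\begin{prop}\label{prop:many}
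Let $d\le3$, $0<\e\le c$, $0\le\mu\le c\ell^{-2}$ and $|f|\le c\ell^{-2}$. With high probability, $\mc H$ has at least $e^{c(L/\ell)^d}$ local minima with $|\bar u|\le C$.
\end{prop}

We will use the following observation. Suppose that $U^-<U^+$ pointwise, and that
\begin{equation}\label{eq:trap}
\partial_x\mc H(U^-)<0<\partial_x\mc H(U^+)\qquad\text{for all }x .
\end{equation}
The derivative $\partial_x\mc H$ is nonincreasing in each $u_y$ with $y\ne x$. So it is positive on the upper $x$-face of the box $[U^-,U^+]$ and negative on the lower one. The minimum of $\mc H$ over this box is then attained in the interior, and is a local minimum of $\mc H$.

\begin{proof}[Proof of Proposition \ref{prop:many}]
We use the units of Section \ref{sec:pin}. Apply Proposition \ref{prop:local} with $\eta=1/(2000d^2)$ and a small $\varrho=\varrho(d)$ to be chosen.

Place on the torus a product grid of centers, with spacings between $R/(16d)$ and $R/(8d)$. We identify it with a discrete torus $\T$, in which diagonal neighbors are adjacent. Then $|\T|\ge c(L/\ell)^d$. For a site $y$, let $z(y)$ be a nearest center in each coordinate.

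Call $(z,j)\in\T\times\Z$ \emph{good} if \eqref{eq:local} has a solution for the translated potential $\mc V(z+\cdot,\eta Aj+\cdot)$. This event depends only on $\mc V$ in $(z+Q_R)\times[\eta Aj-A,\eta Aj+A]$. So these events have a range of dependence bounded in terms of $d$ alone. In particular, any $k$ distinct points are all bad with probability at most $\varrho^{k/C}$, where $C=C(d)$.

\emph{Step 1: a surface of good points.} This is the argument of \cite{DDGHS}. Let $j^0:\T\to\Z$ be deterministic and $1$-Lipschitz. Consider paths that start on the graph of $j^0$ and use two kinds of steps:
\[
(z,j)\to(z,j+1)\ \text{ if $(z,j)$ is bad},\qquad(z,j)\to(z',j-2)\ \text{ if $z'$ is adjacent to $z$}.
\]
Let $j_z$ be the largest height that can be reached above $z$. We may restrict to self-avoiding paths. A path with $k$ steps of the first kind and $k'$ of the second ends at most $k-k'$ above the graph of $j^0$. Hence
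\[
\P(j_z\ge j^0_z+i)\le\sum_{k\ge i}\big(C\varrho^{1/C}\big)^k,\qquad i\ge1,
\]
again with $C=C(d)$. Fix $\varrho$ so that $C\varrho^{1/C}\le1/4$. Then $j$ is almost surely finite and $\E[j_z-j_z^0]\le1$. By construction $j\ge j^0$, the function $j$ is $2$-Lipschitz, and every $(z,j_z)$ is good.

Allowing only paths of bounded length approximates $j_z-j^0_z$ in $L^1$, uniformly, by bounded variables with a finite range of dependence. Chebyshev's inequality then gives
\begin{equation}\label{eq:LLN}
\P\Big(\avg_z(j_z-j_z^0)>2\Big)\to0\qquad(L\to\infty),
\end{equation}
uniformly in $j^0$.

\emph{Step 2: gluing.} Let $u_z$ be the local solution attached to $(z,j_z)$, translated back, and set
\[
U(y)=\min\{u_z(y):|y-z|\le R/2\}.
\]
The centers in this minimum are within distance $10d$ of $z(y)$ in $\T$, so $|j_z-j_{z(y)}|\le20d$. In particular $|U(y)-\eta Aj_{z(y)}|\le A$.

We have $q(y-z(y))\le A/(128d^2)$, while $q(y-z)\ge A/(32d)$ if $|y-z|\ge R/4$. By the choice of $\eta$, the minimum is attained at a center $z$ with $|y-z|<R/4$. Then $U\le u_z$ at the neighbors of $y$, with equality at $y$. Therefore
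\[
-\Delta U+\mc V'(y,U)\ge\kappa\qquad\text{everywhere}.
\]

\emph{Step 3: a minimum near a given profile.} Let $a$ be a large integer, and let $\Phi:\T\to\{0,\dots,a\}$ be $1$-Lipschitz. We also write $\Phi(y)$ for $\Phi(z(y))$. Steps 1 and 2 with $j^0=\Phi+\lceil2/\eta\rceil$ give a function $U^+$. Apply them also to $\mc V(y,-t)$, which has the same law as $\mc V$, and to the profile $-\Phi$. After a change of sign, this gives a function $U^-$. They satisfy
\[
U^-<\eta A\Phi<U^+,\qquad\pm\big(-\Delta U^\pm+\mc V'(y,U^\pm)\big)\ge\kappa .
\]
In particular $U^+\ge0$ and $U^-\le\eta Aa$. So \eqref{eq:trap} holds provided that $r^2|f|\le\kappa/3$ and $r^2\mu\,\eta Aa\le\kappa/3$. Once $a$ is fixed, these conditions follow from the hypotheses. By \eqref{eq:LLN}, with high probability, uniformly in $\Phi$, there is a local minimum $u_\Phi$ with
\begin{equation}\label{eq:near}
\avg_y|u_\Phi(y)-\eta A\Phi(y)|\le CA ,
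\end{equation}
where $C$ does not depend on $a$.

\emph{Step 4: counting.} Choose $N\ge c|\T|/a^d$ tents $\Phi_i=(a-\operatorname{dist}(\cdot,z_i))_+$ with disjoint supports, separated from each other. For $I\subset\{1,\dots,N\}$, set $\Phi_I=\sum_{i\in I}\Phi_i$. By Markov's inequality, with high probability \eqref{eq:near} holds for at least half of the $2^N$ profiles $\Phi_I$.

If $|I\triangle I'|\ge N/4$, then $\avg_y|\Phi_I-\Phi_{I'}|\ge ca$. Fix $a$ so large that \eqref{eq:near} then forces the two minima to differ. A Hamming ball of radius $N/4$ contains at most $2^Ne^{-N/8}$ sets. So there are at least $\frac12e^{N/8}$ distinct minima, and by \eqref{eq:near} their mean heights are bounded by a constant.
\end{proof}

\subsection{Arbitrary mass.}

\begin{proof}[Proof of Proposition \ref{prop:allmass}]
We return to lattice units. The variables
\[
\zeta_x=1+\sup_{|t|\ge3}\big(\e|V_x'(t)|-\mu|t|/2\big)_+
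\]
are independent, identically distributed and integrable. Set $U=3+(\mu/2-\Delta)^{-1}\zeta$. Then $U\ge3$, and \eqref{eq:trap} holds with $U^\pm=\pm U$. By the law of large numbers, $\bar U\le K$ with high probability, for some $K=K(B,\e,\mu)$. In that case, at least half of the sites $x$ satisfy $\sum_{y\sim x}U_y\le4dK$.

Mark such a site if both $\e V_x'(-1)$ and $-\e V_x'(1)$ exceed $4dK+2d+\mu$. These conditions have positive probability, and they are independent of each other and of $\zeta$. So with high probability a fixed positive fraction of the sites is marked.

At each marked site choose one of the intervals $[-U_x,-1]$ and $[1,U_x]$. At the other sites take $[-U_x,U_x]$. Each resulting box satisfies \eqref{eq:trap}, so it contains a local minimum. These boxes are disjoint, and there are at least $e^{c_0L^d}$ of them.
\end{proof}

\end{document}
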